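\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\abc}{(a,b,c)}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
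\newcommand{\cV}{\mathcal V}
\newcommand{\data}{\mathbf d}

\title[Hearing homogeneous 3-spheres]{Homogeneous 3-spheres of small eccentricity are determined by their spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a homogeneous metric on the 3-sphere that is close enough to a round one is determined up to isometry by its Laplace spectrum, among all closed Riemannian manifolds.
Nothing is assumed about the symmetries, the curvature or the topology of the competing manifold.
Apart from the round ones, these metrics are not locally symmetric.

Twelve spectral invariants suffice, namely three heat invariants and nine eigenvalues.
They control the metric in the Sobolev norm $H^2$ through a H\"older estimate with optimal exponent $1/2$.
The same results hold for left-invariant metrics on $\SO(3)$.
\end{abstract}

\maketitle

\tableofcontents

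\section{Introduction}\label{sec:intro}

Given a closed Riemannian manifold $(M,g)$, we list the eigenvalues of its Laplace--Beltrami operator $\Delta_g$, with multiplicities, as
\begin{equation*}
0=\lambda_0(M,g)\leq\lambda_1(M,g)\leq\lambda_2(M,g)\leq\cdots.
\end{equation*}
We say that $(M,g)$ is \emph{determined by its spectrum} if every closed Riemannian manifold with the same list is isometric to $(M,g)$.

Few manifolds are known to have this property.
The classical examples include the round spheres of dimension at most six (Berger~\cite{Be68}, Tanno~\cite{Ta73}) and the three-dimensional spherical space forms (Ikeda~\cite{Ik80}).
All the examples that we know from the literature are locally symmetric.
For other metrics, the available uniqueness theorems restrict the competitor to a special class.

The purpose of this article is to remove that restriction for an open set of homogeneous metrics on $S^3$ and on the real projective space $P^3(\R)$.

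Throughout, $G$ is either $\SU(2)\cong S^3$ or $\SO(3)\cong P^3(\R)$.
We fix a basis $\{X_1,X_2,X_3\}$ of its Lie algebra $\mathfrak g$ with $[X_1,X_2]=2X_3$ and cyclically.
Following Lauret~\cite{La19}, we write $g_{\abc}$ for the left-invariant metric that makes $\{aX_1,bX_2,cX_3\}$ orthonormal.
Every homogeneous metric on $G$ is isometric to one of these with $a\geq b\geq c>0$.
The metric $g_0:=g_{(1,1,1)}$ has constant curvature one, and we think of $a/c-1$ as the eccentricity of $g_{\abc}$.

\begin{theorem}\label{thm1:main}
There is $\varepsilon>0$ with the following property.
If $G$ is $\SU(2)$ or $\SO(3)$, $a\geq b\geq c>0$ and $a/c<1+\varepsilon$, then every closed Riemannian manifold isospectral to $(G,g_{\abc})$ is isometric to it.
\end{theorem}

The theorem covers all Berger spheres near the round one, and also the nearby metrics with three different parameters.
None of the non-round ones is Einstein or locally symmetric.
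We do not settle the case of large eccentricity, and our proof gives no numerical value for $\varepsilon$.

\subsection{Earlier work on inverse spectral geometry}\label{subsec1:earlier}
Lauret~\cite[Thm.~1.5]{La19} and, independently, Schmidt and Sutton (see \cite{LSS21}) proved that isospectral \emph{left-invariant} metrics on $G$ are isometric.
Lin, Schmidt and Sutton~\cite{LSS21} enlarged the class of competitors to locally homogeneous three-manifolds.
Bettiol, Lauret and Piccione~\cite{BLP22} obtained uniqueness among the homogeneous metrics on compact rank one symmetric spaces, and Henkel and Lauret~\cite{HL26} treated the Hodge Laplacian of left-invariant metrics on $G$.
In all these results the competitor is locally homogeneous by hypothesis.
The main point of Theorem~\ref{thm1:main} is that its homogeneity can be deduced from the spectrum.

No general principle gives this.
Szab\'o~\cite{Sz99} found homogeneous manifolds isospectral to manifolds that are not even locally homogeneous.
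Closeness to a round metric is not enough either, since Gordon~\cite{Go01} constructed isospectral deformations arbitrarily near the round metric on spheres of high dimension.

Theorem~\ref{thm1:main} may be viewed as a counterpart, for closed manifolds, of the theorem of Hezari and Zelditch~\cite{HZ22} that ellipses of small eccentricity are determined by their spectra among all smooth plane domains.
The methods are different: we use neither the wave trace nor the geodesic flow.

\subsection{Finitely many invariants and stability}\label{subsec1:stability}
The number $8$ is an eigenvalue of $(G,g_0)$ of multiplicity nine.
It occupies the positions
\begin{equation*}
J=\{5,\dots,13\}\quad\text{if }G=\SU(2),\qquad J=\{1,\dots,9\}\quad\text{if }G=\SO(3).
\end{equation*}
For a closed three-manifold $(M,g)$ with heat invariants $a_0,a_1,a_2$ (see \eqref{eq2:heat}), we put
\begin{equation*}
\data(M,g)=\big(a_0,\,a_1,\,a_2,\,(\lambda_j(M,g))_{j\in J}\big)\in\R^{12}.
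\end{equation*}
We give $\R^{12}$ the maximum norm.
Sobolev norms of tensors on $G$ always refer to $g_0$.

\begin{theorem}\label{thm1:stability}
There are $\delta,C>0$ with the following property.
Let $a,b,c\in(1-\delta,1+\delta)$, and let $(M,g)$ be a closed connected Riemannian three-manifold with $|\data(M,g)-\data(G,g_0)|<\delta$.
Then there is a diffeomorphism $\psi:G\to M$ such that
\begin{equation}\label{eq1:stability}
\|\psi^*g-g_{\abc}\|_{H^2}\leq C\,\big|\data(M,g)-\data(G,g_{\abc})\big|^{1/2}.
\end{equation}
The exponent $1/2$ cannot be increased.
\end{theorem}

Finitely many eigenvalues alone could not suffice, because Colin de Verdi\`ere~\cite{CdV87} showed that any finite part of the spectrum can be prescribed on any closed manifold of dimension at least three.

\subsection{The method}\label{subsec1:method}
As in the work of Berger and Tanno, a combination of $a_0,a_1,a_2$ measures the $L^2$ distance from constant curvature.
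Integral pinching theorems then place the competitor near $g_0$.
The difficulty is that this quantity is positive on a non-round model, so no sum of squares is forced to vanish.

We use a second combination $\cF$ of the same invariants.
Modulo diffeomorphisms, its Hessian at $g_0$ is nonnegative and its kernel has dimension ten.
The kernel is the sum of the left-invariant and the right-invariant traceless tensors.
Thus $\cF$ controls everything except a possible mixture of left- and right-invariant deformations.
We rule out such a mixture by a quartic polynomial in the nine eigenvalues near $8$.
This polynomial vanishes on homogeneous metrics, and to leading order it is a multiple of the product of the squared sizes of the two components.

Second variations of heat invariants were used for local rigidity of constant curvature metrics by Kuwabara~\cite{Ku80} and Sharafutdinov~\cite{Sh09}.
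The second variation of quadratic curvature functionals at $g_0$, and the role of Berger spheres in its degeneration, appear in the work of Gursky and Viaclovsky~\cite{GV15}.
The nine eigenvalues of a left-invariant metric are computed in \cite[Ex.~3.2]{La19}, and power sums of the eigenvalues belonging to one representation were used in \cite{GSS10}.

\medskip

Section~\ref{sec:prelim} collects the facts we need on heat invariants, left-invariant metrics and tensors on the round sphere.
Section~\ref{sec:gauge} puts the competitor in a normal form near $g_0$.
Section~\ref{sec:invariants} studies the two spectral quantities just described, and Section~\ref{sec:rigidity} contains the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

Laplacians are nonnegative operators.
On $G$, unlabelled traces, covariant derivatives, inner products and integrals refer to $g_0$, which we also use to raise and lower indices.
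A superscript $\circ$ denotes the traceless part.
We write $V_0=\vol(G,g_0)$, which is $2\pi^2$ or $\pi^2$.

\subsection{Heat invariants}\label{subsec:heat}
On a closed $n$-manifold one has
\begin{equation*}
\sum_j e^{-\tau\lambda_j}\sim(4\pi\tau)^{-n/2}(a_0+a_1\tau+a_2\tau^2+\cdots)\qquad(\tau\to0^+),
\end{equation*}
see \cite{BGM}.
Hence the spectrum determines $n$ and each $a_j$.
For $n=3$,
\begin{equation}\label{eq2:heat}
a_0=\vol(M,g),\quad a_1=\frac16\int_M\Scal\,dV_g,\quad a_2=\frac1{120}\int_M\big(\Scal^2+2|\Ric|^2\big)\,dV_g.
\end{equation}
Let $Z_g=\Ric_g-2g$, so that $\tr_gZ_g=\Scal_g-6$.
We will use the two spectral invariants
\begin{align}
\cD(g)&:=\int_M\big(2|Z_g|_g^2+(\tr_gZ_g)^2\big)\,dV_g=120a_2-120a_1+60a_0,\label{eq2:D}\\
\cF(g)&:=\cD(g)+16\int_M(\Scal_g-2)\,dV_g=120a_2-24a_1+28a_0.\label{eq2:F}
\end{align}

\subsection{Left-invariant metrics}\label{subsec:leftinv}
For a positive definite symmetric $3\times3$ matrix $A$, let $\gamma_A$ be the left-invariant metric with matrix $A^{-1}$ in the basis $\{X_i\}$.
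Thus $g_{\abc}=\gamma_{\diag(a^2,b^2,c^2)}$.
Pulling back by right translations replaces $A$ by its conjugates under $\SO(3)$.

The volume of $g_{\abc}$ is $V_0/(abc)$.
By Milnor~\cite[Thm.~4.3]{Mi76}, its principal Ricci curvatures are $2\mu_2\mu_3$, $2\mu_1\mu_3$ and $2\mu_1\mu_2$, where $\mu_1=(a^2b^2+a^2c^2-b^2c^2)/(abc)$ and $\mu_2,\mu_3$ are obtained cyclically.
Consequently
\begin{equation}\label{eq2:Fhom}
\cF(\gamma_A)=(\det A)^{-5/2}P(A),
\end{equation}
where $P$ is a symmetric polynomial in the eigenvalues of $A$.

The eigenspace $W$ of $\Delta_{g_0}$ with eigenvalue $8$ consists of the matrix coefficients of the adjoint representation.
We identify $\mathfrak g\otimes\mathfrak g$ with $W$ by sending $Y\otimes Y'$ to the function $x\mapsto\langle Y,\Ad(x)Y'\rangle$.
This is an isometry up to a constant factor.
Left translations act on the first factor by $\Ad$, and the inversion $x\mapsto x^{-1}$ exchanges the factors.
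A left-invariant field $X$ acts by $1\otimes\ad X$.
Since $\Delta_{\gamma_A}=-\sum A_{ij}X_iX_j$, it follows that
\begin{equation}\label{eq2:DeltaW}
\Delta_{\gamma_A}|_W=1\otimes4\big((\tr A)I-A\big).
\end{equation}
For $g_{\abc}$ we recover the eigenvalues $4(b^2+c^2)$, $4(a^2+c^2)$, $4(a^2+b^2)$ of \cite[Ex.~3.2]{La19}, each counted three times.

\subsection{Divergence-free tensors}\label{subsec:tensors}
Let $\cE$ be the Hilbert space of symmetric $2$-tensors $s$ on $G$ of class $H^2$ with $\dv s=0$.
We write $\|s\|$ for the $H^2$ norm and $\|s\|_2$ for the $L^2$ norm.
In dimension three, $H^2$ is a Banach algebra, and it embeds in $C^0$ and in $W^{1,4}$.

Let $\cL$ be the space of left-invariant symmetric $2$-tensors.
It lies in $\cE$, because $\dv X_i=0$ and $\nabla_{X_i}X_j=\frac12[X_i,X_j]$.
We denote by $\cV_L\subset\cL$ the traceless ones, by $\cV_R$ the traceless right-invariant ones, and we put $\cV=\cV_L\oplus\cV_R$.
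Invariant tensors are identified with their matrices at the identity.
Inversion is an isometry of $g_0$ that exchanges $\cV_L$ and $\cV_R$.

We write $\av$ for the average over left translations, both of tensors and of endomorphisms of $W$.
On $\cE$ it is the $L^2$-orthogonal projection onto $\cL$.
It annihilates $\cV_R$, which is a nontrivial irreducible module for left translations.

Let $\Delta_L$ be the Lichnerowicz Laplacian of $g_0$, and put
\begin{equation*}
Ls:=\Delta_Ls-4s=\nabla^*\nabla s+2s-2(\tr s)g_0.
\end{equation*}
As $g_0$ has parallel Ricci tensor, the trace, the divergence and the Hessian intertwine $\Delta_L$ with the Hodge Laplacian.
Hence every $s\in\cE$ is an orthogonal sum of smooth tensors $s_\nu\in\cE$ with $Ls_\nu=\nu s_\nu$.
By ellipticity, $\|s\|^2$ is comparable to $\sum_\nu(1+\nu^2)\|s_\nu\|_2^2$.

\begin{lemma}\label{lem2:spectrum}
The eigenvalues of $L$ on $\cE$ smaller than $11$ are $-4$, $4$ and $8$.
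The corresponding eigenspaces are $\R g_0$, $\{\nabla^2\varphi+6\varphi g_0:\varphi\in W\}$ and $\cV$.
\end{lemma}

\begin{proof}
The tensors on $\SO(3)$ are the antipodally invariant tensors on $S^3$, and the three spaces listed consist of such tensors.
So we may assume that $G=S^3$.

Let $Ls=\nu s$ with $s\in\cE$, and suppose $\tr s\neq0$.
Then $\tr s$ is an eigenfunction with eigenvalue $\lambda=\nu+4\in\{0,3,8,15,\dots\}$.
If $\Delta\varphi=3\varphi$, then $\nabla^2\varphi=-\varphi g_0$, so $\int\varphi\tr s=-\int\langle\nabla^2\varphi,s\rangle=0$.
Therefore $\lambda\ne3$.
For $\Delta\varphi=\lambda\varphi$, the tensor $s_\varphi=\nabla^2\varphi+(\lambda-2)\varphi g_0$ is divergence-free, has trace $(2\lambda-6)\varphi$, and satisfies $Ls_\varphi=\nu s_\varphi$.
Taking $\varphi=\tr s/(2\lambda-6)$ makes $s-s_\varphi$ traceless.

On traceless divergence-free tensors of $S^3$, the eigenvalues of $\nabla^*\nabla$ are $j(j+2)-2$ for $j\geq2$, with multiplicity $2(j-1)(j+3)$; see \cite{RO84}.
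Thus $L$ has eigenvalues $8,15,\dots$ on these tensors, and $8$ has multiplicity ten.
On $\cV_L$, the operators $\nabla_{X_i}$ act as the standard generators of $\mathfrak{so}(3)$, so $\nabla^*\nabla=6$ there.
By inversion the same holds on $\cV_R$.
Since $\dim\cV=10$, the lemma follows.
\end{proof}

We parametrize metrics by their inverses, weighted with the volume density.
If $\sigma=g_0+s$ is positive definite, let
\begin{equation}\label{eq2:gs}
g_s=(\det\sigma)\,\sigma^{-1}.
\end{equation}
Then
\begin{equation*}
dV_{g_s}=(\det\sigma)\,dV_{g_0},\qquad|df|_{g_s}^2\,dV_{g_s}=\sigma(df,df)\,dV_{g_0}.
\end{equation*}
Every metric on $G$ has this form for a unique symmetric tensor $s$, and $s\mapsto g_s$ is a local diffeomorphism at $0$ in $H^2$.
For $s\in\cL$ we have $g_s=\gamma_A$ with $A=(I+s)/\det(I+s)$.

\section{Almost round three-manifolds}\label{sec:gauge}

This section reduces the problem to a neighborhood of the origin in $\cE$.

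\begin{proposition}\label{prop3:gauge}
For each $r>0$ there is $\delta>0$ such that the following holds.
If $(M,g)$ is a closed connected three-manifold with $|\vol(M,g)-V_0|<\delta$ and $\cD(g)<\delta$, then $(M,g)$ is isometric to $(G,g_s)$ for a smooth $s\in\cE$ with $\|s\|<r$.
\end{proposition}

\subsection{Integral pinching}\label{subsec:pinching}
We quote two results about closed connected $n$-manifolds.
In both, $p>n/2$.

\begin{theorem}[Aubry {\cite[Thm.~1.2]{Au07}}]\label{thm3:Aubry}
Let $\underline{\Ric}$ be the lowest eigenvalue of the Ricci tensor, and let $\rho=\vol(M)^{-1}\int_M(n-1-\underline{\Ric})_+^p$.
There is $C=C(n,p)$ such that $\rho\leq1/C$ implies $\operatorname{diam}(M)\leq\pi(1+C\rho^{1/10})$.
\end{theorem}

\begin{theorem}[Petersen and Wei {\cite[\S1]{PW97}}; see also \cite{Pe97}]\label{thm3:PW}
Let $(M_j,g_j)$ have volumes bounded away from zero and diameters bounded above.
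Suppose that the curvature tensor of $g_j$ minus the tensor of constant curvature one tends to zero in $L^p$.
Then, along a subsequence, there are a closed manifold $(M_\infty,g_\infty)$ of constant curvature one and diffeomorphisms $\psi_j:M_\infty\to M_j$ such that $\psi_j^*g_j\to g_\infty$ in $C^\alpha$ for all $\alpha<\min\{1,2-n/p\}$.
\end{theorem}

\subsection{The harmonic gauge}\label{subsec:harmonic}
The next lemma is a low-regularity form of a standard construction.
We fix $\alpha=1/4$.

\begin{lemma}\label{lem3:harmonic}
Let $g_j$ be smooth metrics on $G$ converging to $g_0$ in $C^\alpha$.
For large $j$ there are smooth diffeomorphisms $\phi_j$ of $G$, converging to the identity in $C^1$, such that $\phi_j:(G,g_j)\to(G,g_0)$ is harmonic.
\end{lemma}

\begin{proof}
For a small vector field $X$ of class $C^{1,\alpha}$, let $\phi_X(x)=\exp_xX(x)$.
With $\sigma$ as in \eqref{eq2:gs}, the energy of $\phi_X:(G,g_s)\to(G,g_0)$ is
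\begin{equation*}
E_\sigma(X)=\frac12\int_G\langle\sigma,\phi_X^*g_0\rangle.
\end{equation*}
Its Euler--Lagrange operator has the form $\dv F+Y$, where $F$ and $Y$ are smooth pointwise functions of $(\sigma,X,\nabla X)$.
It is therefore a smooth map from a neighborhood of $(g_0,0)$ in $C^\alpha\times C^{1,\alpha}$ to the space $C^{\alpha-1}$ of distributions $\dv F+Y$ with $F,Y\in C^\alpha$.

This operator vanishes at $(g_0,0)$.
Its derivative in $X$ there is the Jacobi operator $\nabla^*\nabla-2$ of the identity map.
The kernel of that operator is the $4$-eigenspace of the Hodge Laplacian on $1$-forms, which consists of the Killing fields.
Let $\mathcal X\subset C^{1,\alpha}$ be the $L^2$-orthogonal complement of the Killing fields.
By Schauder theory, the Jacobi operator maps $\mathcal X$ isomorphically onto their annihilator in $C^{\alpha-1}$.
The implicit function theorem gives $X(\sigma)\in\mathcal X$, tending to $0$ as $\sigma\to g_0$, at which $dE_\sigma$ vanishes on $\mathcal X$.

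The energy does not change when $\phi_X$ is followed by an isometry of $g_0$.
The corresponding variations of $X$ depend continuously on $X$ and are the Killing fields when $X=0$.
So they span a complement of $\mathcal X$ when $X$ is small, and $X(\sigma)$ is a critical point of $E_\sigma$.
For smooth $\sigma$, the harmonic map $\phi_{X(\sigma)}$ is smooth by Schauder regularity.
It is a diffeomorphism because it is $C^1$-close to the identity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop3:gauge}]
It is enough to take a sequence $(M_j,g_j)$ with $\vol(M_j,g_j)\to V_0$ and $\cD(g_j)\to0$, and to show that a subsequence is represented by smooth tensors $s_j\in\cE$ with $\|s_j\|\to0$.

By \eqref{eq2:D}, $Z_{g_j}\to0$ in $L^2$.
In dimension three the Ricci tensor determines the curvature tensor linearly.
Hence Theorems~\ref{thm3:Aubry} and~\ref{thm3:PW} apply with $p=2$.
The limit is a spherical space form of volume $V_0$.
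The only group of order two that acts freely and isometrically on $S^3$ is $\{\pm1\}$, so the limit is $(G,g_0)$.
Thus we may assume that $g_j$ is a smooth metric on $G$ and that $g_j\to g_0$ in $C^\alpha$.

Let $\hat g_j=(\phi_j)_*g_j$, with $\phi_j$ from Lemma~\ref{lem3:harmonic}, and write $\hat g_j=g_{s_j}=g_0+h_j$.
Then $h_j\to0$ uniformly, and the identity $(G,\hat g_j)\to(G,g_0)$ is harmonic.
The first variation of its energy along a vector field $Y$ is $\int\langle g_0+s_j,\nabla Y\rangle$.
Therefore $\dv s_j=0$.

It remains to show that $h_j\to0$ in $H^2$.
We drop the index $j$.
Harmonicity of the identity means that the DeTurck field of $\hat g$ relative to $g_0$ vanishes.
The usual formula for the Ricci tensor in this gauge (see \cite[Lem.~2.1]{Shi89}) reads
\begin{equation*}
-2\Ric_{\hat g}=\hat g^{kl}\nabla_k\nabla_lh+\hat g^{-1}*\hat g^{-1}*\nabla h*\nabla h+R(\hat g).
\end{equation*}
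Here $*$ denotes contractions, and $R$ is a smooth pointwise function with $R(g_0)=-4g_0$.
Consequently
\begin{equation*}
|\nabla^*\nabla h|\leq C\big(|Z_{\hat g}|+|h|\,|\nabla^2h|+|\nabla h|^2+|h|\big).
\end{equation*}
Integration by parts gives $\|\nabla h\|_{L^4}^2\leq C\|h\|_{C^0}\|\nabla^2h\|_2$.
The $L^2$ elliptic estimate now yields
\begin{equation*}
\|h\|\leq C\big(\|Z_{\hat g}\|_2+\|h\|_{C^0}\|h\|+\|h\|_{C^0}\big).
\end{equation*}
Since $h$ is smooth and $\|h\|_{C^0}\to0$, the middle term can be absorbed.
Hence $\|h_j\|\to0$, and so $\|s_j\|\to0$.
\end{proof}

\section{Two spectral quantities near the round metric}\label{sec:invariants}

From now on $s$ ranges over a small ball about the origin of $\cE$, and we abbreviate $\cF(g_s)$ to $\cF(s)$.
Norms on finite-dimensional spaces are denoted by $|\cdot|$.

\subsection{The combination of heat invariants}\label{subsec:hessian}
The Ricci tensor of $g_0+h$ is a sum of terms linear in $\nabla^2h$, quadratic in $\nabla h$, or free of derivatives, with coefficients that are smooth functions of $h$.
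It is therefore a smooth map from a ball in $H^2$ to $L^2$, and $\cF$ is a smooth function of $s$.
We shrink the ball so that its derivatives of order at most three are bounded.

\begin{proposition}\label{prop4:hessian}
We have $\cF(s)=\cF(0)+Q(s)+O(\|s\|^3)$ for a continuous quadratic form $Q$ on $\cE$.
There is $c_0>0$ such that
\begin{equation*}
Q(v+s')=Q(s')\geq c_0\|s'\|^2
\end{equation*}
whenever $v\in\cV$ and $s'\in\cE$ is $L^2$-orthogonal to $\cV$.
\end{proposition}

\begin{proof}
By \eqref{eq2:gs}, $g_s=g_0+h+O(\|s\|^2)$ with $h=(\tr s)g_0-s$.
The condition $\dv s=0$ becomes $\dv h=\frac12d\tr h$.
In this gauge the linearization of the Ricci tensor is $\frac12\Delta_Lh$ (see \cite[Thm.~1.174]{Bes}), so the linearization of $Z$ is $\frac12Lh$.
Since $Z_{g_0}=0$, the functional $\cD$ vanishes to second order at $g_0$.
Its quadratic term is
\begin{equation*}
\tfrac12\|Lh\|_2^2+\tfrac14\|\tr Lh\|_2^2.
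\end{equation*}
The $L^2$ gradient of $\int(\Scal_g-2)\,dV_g$ is $-Z_g+\frac12(\tr_gZ_g)g$.
Thus this functional is also critical at $g_0$, and its quadratic term is
\begin{equation*}
-\tfrac14\int\langle Lh,h\rangle+\tfrac18\int(\tr Lh)(\tr h).
\end{equation*}
By \eqref{eq2:F}, $Q(s)$ is the first expression plus $16$ times the second.

The map $s\mapsto h$ is a pointwise isomorphism that commutes with $L$.
Different eigenspaces of $L$ are therefore $Q$-orthogonal.
If $Ls=\nu s$, we use $|h|^2=|h^\circ|^2+\frac13(\tr h)^2$ to obtain
\begin{equation}\label{eq4:Q}
Q(s)=\tfrac12\nu(\nu-8)\|h^\circ\|_2^2+\tfrac1{12}\nu(5\nu+8)\|\tr h\|_2^2.
\end{equation}
We go through the cases of Lemma~\ref{lem2:spectrum}.
\begin{itemize}
\item If $\nu=-4$, then $h^\circ=0$ and $Q(s)=4\|\tr h\|_2^2$.
\item If $\nu=4$, then $s=\nabla^2\varphi+6\varphi g_0$ with $\Delta\varphi=8\varphi$.
Here $\tr h=20\varphi$, and Bochner's formula gives $\|h^\circ\|_2^2=\|(\nabla^2\varphi)^\circ\|_2^2=\frac{80}3\|\varphi\|_2^2$.
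So $Q(s)=3520\|\varphi\|_2^2$.
\item If $\nu=8$, then $s\in\cV$ and $\tr h=0$, so $Q(s)=0$.
\item If $\nu\geq11$, then \eqref{eq4:Q} gives $Q(s)\geq\frac3{22}\nu^2\|h\|_2^2$.
\end{itemize}
Summing over $\nu$ proves the proposition.
\end{proof}

For a symmetric operator $N$ on a Euclidean space of dimension $d$, we put
\begin{equation*}
m_1(N)=\frac1d\tr N,\qquad m_j(N)=\frac1d\tr\big((N^\circ)^j\big)\quad(j\geq2).
\end{equation*}
Note that $m_j(1\otimes u)=m_j(u)$.
In view of \eqref{eq2:DeltaW}, we define for small $\ell\in\cL$
\begin{equation}\label{eq4:t}
t(\ell)=4\big((\tr A)I-A\big),\qquad A=\frac{I+\ell}{\det(I+\ell)}.
\end{equation}
The map $t$ commutes with conjugation by $\SO(3)$, and it is a local diffeomorphism at $0$.
It satisfies $t(0)=8I$ and $t(\ell)^\circ=-4\ell^\circ/\det(I+\ell)$.

\begin{lemma}\label{lem4:Phi}
There is a smooth function $\Phi$ on a neighborhood of $(8,0,0)\in\R^3$ such that
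\begin{equation*}
\cF(\ell)=\Phi\big(m_1(t(\ell)),m_2(t(\ell)),m_3(t(\ell))\big)
\end{equation*}
for small $\ell\in\cL$.
Moreover, $\partial_1\Phi$ and $\partial_2\Phi$ vanish at $(8,0,0)$.
\end{lemma}

\begin{proof}
With $t=t(\ell)$ we have $A=\frac18m_1(t)I-\frac14t^\circ$.
So every symmetric polynomial in the eigenvalues of $A$ is a polynomial in $m_1(t),m_2(t),m_3(t)$, and \eqref{eq2:Fhom} provides $\Phi$.

Along $\ell=\tau g_0$ we have $m_1=8(1+\tau)^{-2}$ and $m_2=m_3=0$.
Since $d\cF_0=0$, we get $\partial_1\Phi(8,0,0)=0$.
Along $\ell=\tau v$ with $0\neq v\in\cV_L$, we have
\begin{equation*}
m_1=8+O(\tau^2),\qquad m_2=16m_2(v)\tau^2+O(\tau^3),\qquad m_3=O(\tau^3).
\end{equation*}
Proposition~\ref{prop4:hessian} gives $\cF(\tau v)=\cF(0)+O(\tau^3)$, hence $\partial_2\Phi(8,0,0)=0$.
\end{proof}

\subsection{The nine eigenvalues near 8}\label{subsec:cluster}
Individual eigenvalues are not smooth functions of the metric, so we encode them in a smooth family of matrices.

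\begin{proposition}\label{prop4:T}
There is a smooth map $T$ from a ball about the origin of $\cE$ to the symmetric endomorphisms of $W$, with bounded first and second derivatives, such that:
\begin{enumerate}
\item $T$ is equivariant under the isometry group of $g_0$;
\item for smooth $s$, the eigenvalues of $T(s)$ are the numbers $\lambda_j(G,g_s)$ with $j\in J$;
\item $T(\ell)=1\otimes t(\ell)$ for $\ell\in\cL$, and $dT_0(\beta)=-4\beta\otimes1$ for $\beta\in\cV_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma=g_0+s$ and $\omega=\det\sigma$.
The bilinear form $\int\big(\sigma(df,df')+\omega ff'\big)$ defines an invertible operator $P_s:H^1\to H^{-1}$.
It depends smoothly on $s$, because $H^2\subset C^0$.
Thus $B(s)=\omega^{1/2}P_s^{-1}\omega^{1/2}$ is a smooth family of compact self-adjoint operators on $L^2(G,g_0)$.
Multiplication by $\omega^{1/2}$ makes $(\Delta_{g_s}+1)^{-1}$ unitarily equivalent to $B(s)$.

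The only eigenvalue of $B(0)$ in $[\frac1{10},\frac18]$ is $\frac19$, with eigenspace $W$.
For small $s$, the spectral projection $\Pi(s)$ of $B(s)$ for this interval has rank nine, and it is smooth in $s$ by the Riesz integral formula.
By the min-max principle it corresponds to the indices in $J$.
With $\iota:W\to L^2$ the inclusion, put
\begin{equation*}
U(s)=\Pi(s)\iota\,\big(\iota^*\Pi(s)\iota\big)^{-1/2},\qquad T(s)=\big(U(s)^*B(s)U(s)\big)^{-1}-1.
\end{equation*}
The map $U(s)$ is an isometry from $W$ onto the range of $\Pi(s)$, which gives (2).
Each step of the construction is equivariant, which gives (1).

If $\ell\in\cL$, then $\omega$ is constant and $\Delta_{g_\ell}$ preserves $W$.
Hence $U(\ell)=\iota$, and $T(\ell)=1\otimes t(\ell)$ by \eqref{eq2:DeltaW}.
In particular $dT_0(v)=-4(1\otimes v)$ for $v\in\cV_L$.
Applying inversion completes the proof of (3).
\end{proof}

The adjoint representation is absolutely irreducible.
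So, for every symmetric endomorphism $N$ of $W$, the average $\av N$ has the form $1\otimes u$.
Also,
\begin{equation}\label{eq4:orth}
\av Y=0\quad\Longrightarrow\quad\tr\big((1\otimes u)Y\big)=0\quad\text{for all }u.
\end{equation}
We now introduce the quartic polynomial
\begin{equation*}
\cK(N)=m_4(N)-\tfrac32m_2(N)^2,
\end{equation*}
which depends only on the eigenvalues of $N^\circ$.

\begin{lemma}\label{lem4:K}
Let $u$ and $w$ be traceless symmetric $3\times3$ matrices.
\begin{enumerate}
\item $\cK(1\otimes u+w\otimes1)=3m_2(u)m_2(w)$. In particular, $\cK(1\otimes u)=0$.
\item If $Y,Y'$ are symmetric endomorphisms of $W$ with $\av Y=\av Y'=0$, and $y=|Y|+|Y'|$, then
\begin{equation*}
|\cK(1\otimes u+Y)-\cK(1\otimes u+Y')|\leq C(|u|+y)^2\,y\,|Y-Y'|.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
The Cayley--Hamilton theorem gives $\tr u^4=\frac12(\tr u^2)^2$, that is, $m_4(u)=\frac32m_2(u)^2$.
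The same holds for $w$.
The eigenvalues of $N=1\otimes u+w\otimes1$ are the nine sums of an eigenvalue of $u$ and an eigenvalue of $w$.
Therefore
\begin{equation*}
m_2(N)=m_2(u)+m_2(w),\qquad m_4(N)=m_4(u)+6m_2(u)m_2(w)+m_4(w),
\end{equation*}
and (1) follows.

On the kernel of $\av$, the expression $\cK(1\otimes u+Y)$ is a homogeneous quartic polynomial in $(u,Y)$.
It has no term of degree zero in $Y$ by (1), and no term of degree one in $Y$ by \eqref{eq4:orth}.
Its gradient in $Y$ is thus $O\big((|u|+|Y|)^2|Y|\big)$, which gives (2).
\end{proof}

\section{Spectral rigidity among all metrics}\label{sec:rigidity}

The next proposition is the core of the argument.

\begin{proposition}\label{prop5:local}
There are $r,C>0$ with the following property.
Let $s\in\cE$ be smooth and let $\ell_*\in\cL$, with $\|s\|,\|\ell_*\|\leq r$.
Put $\eta=|\data(G,g_s)-\data(G,g_{\ell_*})|$.
Then there is an isometry $\phi$ of $g_0$ such that $\|\phi^*s-\ell_*\|\leq C\eta^{1/2}$.
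\end{proposition}

\begin{proof}
The number $r$ will be taken small.
Until the last step, the constants implicit in $O(\cdot)$ and $\lesssim$ do not depend on $r$.

We decompose
\begin{equation*}
s=\ell+k,\qquad\ell=\av s,\qquad k=\beta+k',
\end{equation*}
where $\beta$ is the $L^2$-orthogonal projection of $s$ to $\cV_R$.
Then $\av k=0$, the tensor $k'$ is orthogonal to $\cV$, and all these tensors have norm $O(r)$.
The projection of $s$ to $\cV_L$ is $\ell^\circ$.
After pulling back by inversion if necessary, which does not change $\eta$, we may assume that
\begin{equation}\label{eq5:orientation}
|\beta|\leq|\ell^\circ|.
\end{equation}

\smallskip
\emph{Step 1: expansions at $\ell$.}
Left translations fix $\ell$, leave $\cF$ invariant and commute with $T$.
Averaging over them, as in the principle of symmetric criticality~\cite{Pa79}, gives
\begin{equation*}
d\cF_\ell(k)=d\cF_\ell(\av k)=0,\qquad\av\big(dT_\ell(k)\big)=dT_\ell(\av k)=0.
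\end{equation*}
The Hessians of $\cF$ at $\ell$ and at $0$ differ by $O(r)$.
Hence Proposition~\ref{prop4:hessian} yields
\begin{equation}\label{eq5:F}
\cF(s)-\cF(\ell)=Q(k')+O(r\|k\|^2).
\end{equation}
Write $N=T(s)=1\otimes\bar t+Y$ with $\av Y=0$.
Taylor's formula and Proposition~\ref{prop4:T} give
\begin{equation}\label{eq5:N}
\bar t=t(\ell)+O(\|k\|^2),\qquad Y=-4\beta\otimes1+O\big(\|k'\|+r\|k\|\big).
\end{equation}
In particular $|Y|\lesssim\|k\|$.
We put $u=\bar t^{\,\circ}$, so that $N^\circ=1\otimes u+Y$ and $|u|\lesssim r$.

\smallskip
\emph{Step 2: the component $k'$ is small.}
Let $t_*=t(\ell_*)$.
By Proposition~\ref{prop4:T}, the ordered eigenvalues of $N$ and of $1\otimes t_*$ differ by at most $\eta$.
So $|m_j(N)-m_j(t_*)|\lesssim\eta$ for $j=1,2,3$.

By \eqref{eq4:orth}, the terms linear in $Y$ drop out of the moments of $N$.
Thus
\begin{gather*}
m_1(N)=m_1(\bar t),\qquad m_2(N)=m_2(\bar t)+O(\|k\|^2),\\
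m_3(N)=m_3(\bar t)+O(r\|k\|^2).
\end{gather*}
We combine this with the first part of \eqref{eq5:N}, recalling that $u$ and $t(\ell)^\circ$ are $O(r)$.
The result is
\begin{align*}
|m_j(t(\ell))-m_j(t_*)|&\lesssim\|k\|^2+\eta\qquad(j=1,2),\\
|m_3(t(\ell))-m_3(t_*)|&\lesssim r\|k\|^2+\eta.
\end{align*}
The two triples of moments lie within $O(r)$ of $(8,0,0)$.
By Lemma~\ref{lem4:Phi}, on the segment that joins them, $\partial_1\Phi$ and $\partial_2\Phi$ are $O(r)$ and $\partial_3\Phi$ is bounded.
It follows that
\begin{equation*}
|\cF(\ell)-\cF(\ell_*)|\lesssim r\|k\|^2+\eta.
\end{equation*}
On the other hand, $|\cF(s)-\cF(\ell_*)|\lesssim\eta$ by \eqref{eq2:F}.
Now \eqref{eq5:F} and Proposition~\ref{prop4:hessian} give $\|k'\|^2\lesssim r\|k\|^2+\eta$.
Since $\|k\|\lesssim|\beta|+\|k'\|$, we conclude for small $r$ that
\begin{equation}\label{eq5:kprime}
\|k'\|^2\lesssim r|\beta|^2+\eta.
\end{equation}

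\smallskip
\emph{Step 3: the right-invariant component is small.}
We claim that
\begin{equation}\label{eq5:beta}
r|\beta|^2\leq\eta
\end{equation}
if $r$ is small enough.
Suppose instead that $\eta<r|\beta|^2$, so that $\beta\neq0$.
Then \eqref{eq5:kprime} gives $\|k'\|\lesssim r^{1/2}|\beta|$ and $\|k\|\lesssim|\beta|$.
With $w=-4\beta$, the second part of \eqref{eq5:N} becomes
\begin{equation*}
|Y-w\otimes1|\lesssim r^{1/2}|\beta|.
\end{equation*}
The first part gives $u=-4\ell^\circ/\det(I+\ell)+O(r|\beta|)$.
By \eqref{eq5:orientation}, this implies $|\beta|\lesssim|u|$.

Both $Y$ and $w\otimes1$ have average zero.
Lemma~\ref{lem4:K} therefore yields
\begin{equation*}
\cK(N)=3m_2(u)m_2(w)+O\big(r^{1/2}|u|^2|\beta|^2\big).
\end{equation*}
For small $r$ we obtain
\begin{equation}\label{eq5:lower}
|u|^2|\beta|^2\lesssim\cK(N).
\end{equation}

We next bound $\cK(N)$ from above.
By Lemma~\ref{lem4:K}, $\cK(1\otimes t_*)=0$.
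The ordered eigenvalues of $N^\circ$ and of $1\otimes t_*^\circ$ differ by at most $2\eta$.
Also $|N^\circ|\lesssim|u|$ and $\eta<r|\beta|^2\lesssim|u|$.
Since $\cK$ is a homogeneous quartic polynomial in these eigenvalues,
\begin{equation}\label{eq5:upper}
|\cK(N)|\lesssim\eta|u|^3.
\end{equation}
Comparing \eqref{eq5:lower} with \eqref{eq5:upper}, we find $|\beta|^2\lesssim\eta|u|\lesssim r^2|\beta|^2$.
This is impossible for small $r$, and \eqref{eq5:beta} is proved.

\smallskip
\emph{Step 4: the left-invariant component.}
We now fix $r$ and let the constants depend on it.
By \eqref{eq5:kprime} and \eqref{eq5:beta}, $\|k\|\lesssim\eta^{1/2}$.
Hence $N$ differs from $T(\ell)=1\otimes t(\ell)$ by $O(\eta^{1/2})$.
As $\eta$ is bounded, the ordered eigenvalues of $t(\ell)$ and of $t_*$ differ by $O(\eta^{1/2})$.
So some $\SO(3)$-conjugate of $t(\ell)$ lies within $O(\eta^{1/2})$ of $t_*$.

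The map $t$ is equivariant and has a Lipschitz local inverse.
Thus there is a right translation $\phi$ with $\|\phi^*\ell-\ell_*\|\lesssim\eta^{1/2}$.
Since $\|\phi^*k\|=\|k\|$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1:stability}]
Let $r$ be as in Proposition~\ref{prop5:local}.
If $\delta$ is small, then $g_{\abc}=g_{\ell_*}$ for some $\ell_*\in\cL$ with $\|\ell_*\|\leq r$.
By \eqref{eq2:D} and $\cD(g_0)=0$, the hypothesis on $(M,g)$ gives $\cD(g)<300\delta$ and $|\vol(M,g)-V_0|<\delta$.
For small $\delta$, Proposition~\ref{prop3:gauge} then identifies $(M,g)$ with $(G,g_s)$, where $s\in\cE$ is smooth and $\|s\|<r$.
We have $\phi^*g_s=g_{\phi^*s}$ for every isometry $\phi$ of $g_0$, and $s\mapsto g_s$ is Lipschitz in $H^2$.
So \eqref{eq1:stability} follows from Proposition~\ref{prop5:local}.

We turn to the optimality of the exponent.
Each irreducible representation of $G\times G$ occurs with finite multiplicity in $\cE$.
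The equivariant map $dT_0$ has finite rank, so it vanishes on all but finitely many of the eigenspaces of $L$.
Choose a traceless eigentensor $k\in\cE$ with $dT_0(k)=0$ and $Lk\neq0$.

In the direction $k$, the first variations of the volume, of $\int(\Scal-2)$ and of $\cD$ vanish.
Together with $T(\tau k)=8+O(\tau^2)$, this gives
\begin{equation*}
|\data(G,g_{\tau k})-\data(G,g_0)|=O(\tau^2).
\end{equation*}
However, $\cD(g_{\tau k})=\frac12\tau^2\|Lk\|_2^2+O(\tau^3)$.
The functional $\cD$ is invariant under diffeomorphisms, and $\cD(g)\lesssim\|g-g_0\|^2$ near $g_0$.
Hence $|\tau|\lesssim\|\psi^*g_{\tau k}-g_0\|$ for small $\tau$ and every diffeomorphism $\psi$.
No exponent larger than $1/2$ is therefore possible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1:main}]
Let $(M,g)$ be isospectral to $(G,g_{\abc})$.
After rescaling both metrics by the same factor, we may assume that $c=1$.
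The spectrum shows that $M$ is connected and three-dimensional, and that $\data(M,g)=\data(G,g_{\abc})$.
This vector tends to $\data(G,g_0)$ as $a,b\to1$.
If $\varepsilon$ is small, Theorem~\ref{thm1:stability} applies, and the right-hand side of \eqref{eq1:stability} is zero.
Thus $\psi^*g=g_{\abc}$.
\end{proof}

\begin{remark}
Small eccentricity is used in two ways.
It makes $\cD$ small, which puts an arbitrary competitor near the model.
It also lets us work with the Hessian of $\cF$ and the derivative of $T$ at $g_0$.
We have no replacement for either step when $a/c$ is large, and we leave open whether every left-invariant metric on $G$ is determined by its spectrum.
\end{remark}

\end{document}
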